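\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\def\D{{\cal D}}
\def\N{{\cal N}}
\def\H{{\cal H}}
\def\Area{{\rm Area}}
\def\dets{{\rm det}^*}
\def\tr{{\rm tr}\,}

\begin{document}
\title{On the renormalized volume of Schottky fillings of Riemann surfaces: Maldacena's conjecture up to genus eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a compact Riemann surface of genus $g>1$. A conjecture attributed to Maldacena says that $X$ is the conformal boundary of a hyperbolic handlebody of negative renormalized volume. We prove this for every surface of genus $g\leq 8$. We find a handlebody $M$ with
$$V_R(M)\leq 3\pi\Big(\log\frac{Z_X'(1)}{2\pi(g-1)}-\Lambda_g\Big)<0\,,$$
where $Z_X$ is the Selberg zeta-function and $\Lambda_g$ is an explicit number. It follows that, on the whole moduli space of genus two, a handlebody has smaller renormalized volume than all convex co-compact fillings of any other topological type. The proof compares the behavior of the volume and of the determinant of the Laplacian under surgery along an annulus.

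\section{Introduction}

A {\it filling} of a compact Riemann surface $X$ of genus $g>1$ is a connected oriented convex co-compact hyperbolic 3-manifold $M$ with conformal boundary $X$. It is a {\it Schottky filling} if $M$ is a handlebody. Every filling has a finite renormalized volume $V_R(M)$ (\cite{Kras}, \cite{KS}), normalized here so that it vanishes on Fuchsian manifolds. In three-dimensional gravity the partition function of $X$ is expected to be dominated by the filling of least $V_R$. This leads to two problems.
\begin{itemize}
\item {\it Maldacena's conjecture} (\cite{CGS}, \cite{VP}). Every $X$ has a Schottky filling with $V_R<0$. Equivalently, a suitable pair of handlebodies is a smaller filling of $X\sqcup\bar X$ than the Fuchsian manifold.
\item {\it Dominance of handlebodies} (\cite{Sch}, \cite{Yin}, \cite{MRW}). Can a filling which is not a handlebody be smaller than all the Schottky fillings?
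\end{itemize}

The known results on the conjecture require short curves. Vargas Pallete \cite{VP} proved it when $X$ can be cut into holed tori along sufficiently short geodesics. In genus two this requires a separating geodesic shorter than $\pi(\pi-2)/3$. Cremaschi, Giovannini and Schlenker \cite{CGS} proved it when $X$ has enough short geodesics, for instance $3g-3$ of length less than $0.87$, or one of length of order $g^{-3}$. For arbitrary $X$ they obtained a positive upper bound of order $g^3$. Concerning the second problem, Maxfield, Ross and Way \cite{MRW} checked numerically, on a two-dimensional family of surfaces of genus two, that handlebodies dominate certain other fillings. To our knowledge neither problem had been settled on the whole moduli space of any given small genus.

We prove (Theorem \ref{main}) that {\it every} surface of genus $g=2,3,\dots,8$ has a Schottky filling with
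\begin{equation}\label{values}
V_R<-13,\ -12,\ -13,\ -11,\ -9,\ -5,\ -1
\end{equation}
respectively. In genus two this also settles the second problem: handlebodies always dominate (Theorem \ref{dom}). In arbitrary genus the method gives the upper bound $Cg\log g$, and it proves the conjecture for surfaces with $g-5$ disjoint, jointly nonseparating geodesics of length at most $2.2$ (Corollary \ref{allg}).

The key idea comes from Kokotov's paper \cite{Kok}, which in turn builds on Wentworth \cite{Wen}. There the surgery formula of Burghelea, Friedlander and Kappeler \cite{BFK} is applied around a shrinking cut. The contribution of the cut is universal, so it can be evaluated on a symmetric surface. Induction on the genus then determines the unknown constant in a formula for $\dets\Delta$.

We apply this scheme to the difference $\D(M)$ between $V_R/3\pi$ and a normalized $\log(\dets\Delta/\Area)$. The conformal anomalies of the two terms cancel, so one can compute $\D$ in a metric which is flat on the annulus where the surgery is made. The new point is that the annulus need not be long. We bound the remainders in both asymptotics by explicit functions of its modulus, independently of the rest of the surface and of the handlebody (Theorem \ref{surgery}). These bounds are good enough to be used on the collar of a systole of an arbitrary surface. The hyperbolic metric then enters only through an upper bound for $Z_X'(1)$.

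The invariant $\D$ is not new. By Zograf's factorization formula (\cite{Zog}, \cite{MT}) it can be expressed, up to a constant, through the period matrix and a product over the Schottky group, and it was used in this form by Yin \cite{Yin}. That product converges only for some Schottky groups, and we make no use of it. The leading behavior of $V_R$ under the pinching of a compressible curve is also known (\cite{Yin}, \cite{SW}; see \cite{Sch} for a survey which includes the work of Giovannini).

Section 2 treats the volume. Section 3 treats the determinant and contains the proofs of the main results. For $g\geq9$ our upper bound is no longer negative, and we make no claim about the conjecture for general surfaces of such genus.

\section{Families of degenerating handlebodies and asymptotical formulas}

The ball and the solid torus are counted as handlebodies. By Koebe's retrosection theorem, a conformal structure on the boundary of a handlebody determines a convex co-compact hyperbolic structure on its interior. We always use this structure.

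Let $\Sigma$ be a compact oriented Riemannian surface with two boundary circles. We assume that near each of them $\Sigma$ is a flat cylinder of circumference $2\pi$, and we fix angular coordinates on the circles. There are two possibilities.

{\bf Case I.} $\Sigma$ is connected. We set $\epsilon=1$.

{\bf Case II.} $\Sigma$ has two components, each with one boundary circle. We set $\epsilon=0$.

Fix once and for all a {\it cap}: a smooth rotationally symmetric disk which is a flat cylinder of circumference $2\pi$ near its boundary. Let $(X',h')$ be the surface $\Sigma$ closed by two caps. Let $(X_T,h_T)$ be $\Sigma$ with its boundary circles joined by a flat cylinder of length $T$. Throughout,
$$m=\frac{T}{2\pi}\,,\qquad \rho=e^{-T}=e^{-2\pi m}\,,$$
so $m$ is the modulus of the cylinder. Fill each component of $X'$ by an arbitrary handlebody and call the union $M'$. Attaching a 1-handle along the two caps gives a handlebody $M_T$ with boundary $X_T$.

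\subsection{The invariant $\D$ and two examples}

We recall the $W$-volume from \cite{KS}, with the normalization of \cite{BBB} and \cite{CGS}. Let $h$ be a smooth conformal metric on $X=\partial M$. For large $r$ the Epstein surface of $e^{2r}h$ bounds a compact convex set $N_r\subset M$. The part of this surface facing a point of $X$ depends only on the germ of $h$ at that point, written in a projective coordinate. Let $H$ be the mean of the principal curvatures of $\partial N_r$. The number
$$W(M,h)={\rm Vol}(N_r)-\frac12\int_{\partial N_r}H\,dA+\pi r\chi(X)$$
does not depend on $r$. For hyperbolic $h$ it is $V_R(M)$.

We use two standard properties of $W$. The first is the anomaly formula
\begin{equation}\label{anom}
W(M,e^{2u}h)=W(M,h)-\frac14\int_X(|\nabla u|^2+2Ku)\,dA\,.
\end{equation}
The second is the variational formula. Let $h_s$ be a smooth family of metrics with $h_0=e^{2u}|d\xi|^2$, $\xi=x+iy$, whose conformal class is that of $|d\xi+s\mu\,d\bar\xi|^2$ to first order. Let $f$ be the developing map of $X$ into the domain of discontinuity, and let $S_\xi f$ be its Schwarzian derivative. Then
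\begin{equation}\label{var}
\frac{dW}{ds}\Big|_{s=0}=\Re\int_X\mu\,\big(S_\xi f-2u_{\xi\xi}+2u_\xi^2\big)\,dx\,dy+\frac14\int_X\dot K\,dA\,.
\end{equation}
We need (\ref{var}) only in genus $g>1$.

Let $\dets\Delta$ be the zeta-regularized determinant of the Laplacian of $h$, with the zero mode excluded. By Polyakov's formula (see \cite{OPS}), the quantity $3\pi\log(\dets\Delta/\Area)$ also obeys (\ref{anom}). Set $\delta=\frac{1}{4\pi}e^{1/2-4\zeta'(-1)}$. For a handlebody of genus $g\geq0$ the number
\begin{equation}\label{defD}
\D(M)=\frac{W(M,h)}{3\pi}-\log\Big(2^g\,\delta^{\,g-1}\,\frac{\dets\Delta}{\Area(X,h)}\Big)
\end{equation}
is therefore independent of $h$ in its conformal class. We extend $\D$ additively to disjoint unions.

{\bf Example 1: the ball.} For the unit round metric, $N_r$ is a ball of radius $r$ and $W=0$. Also $\dets\Delta/\Area=\delta$ (\cite{OPS}). Thus $\D=0$.

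{\bf Example 2: the solid torus.} Let $X={\mathbb C}^*/q^{\mathbb Z}$, $q=e^{2\pi i\tau}$, with a flat metric. The sets $N_r$ are tubes around a geodesic of length $2\pi\Im\tau$, and one finds $W=-\pi^2\Im\tau$. Since $\dets\Delta/\Area=\Im\tau\,|\eta(\tau)|^4$ (\cite{OPS}),
\begin{equation}\label{torus}
\D=-\log(2\Im\tau)-4\sum_{k\geq1}\log|1-q^k|\,.
\end{equation}

For the hyperbolic metric in genus $g>1$ one has (\cite{Sar})
$$\dets\Delta=Z_X'(1)\big(2\pi e^{4\zeta'(-1)-1/2}\big)^{g-1}=Z_X'(1)(2\delta)^{1-g}\,.$$
Hence
\begin{equation}\label{VRD}
\frac{V_R(M)}{3\pi}=\D(M)+\log\frac{Z_X'(1)}{2\pi(g-1)}\,.
\end{equation}

\subsection{A lemma on univalent functions}

The cylinder in $X_T$ is null-homotopic in $M_T$, so the developing map is single-valued and univalent on it. The following lemma is all that we need to know about this map. Its proof is a version of the classical area method of Grunsky.

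\begin{lemma}\label{univ}
Let $f$ be meromorphic and univalent near the annulus $\sqrt\rho\leq|z|\leq1/\sqrt\rho$, where $\rho\leq1/2$. Let $c_0$ be the constant term of the Laurent series of $z^2S_zf$. Then
$$|c_0|\leq12\sum_{k\geq1}\frac{k\rho^{2k}}{1-\rho^{2k}}\,.$$
\end{lemma}

{\bf Proof.} After a M\"obius transformation we may assume that $f$ has no pole and that $f(\{|z|=1\})$ is a positively oriented curve. The function $(f(w)-f(z))/(w-z)$ has no zeros, and its winding number in each variable is zero. So we can expand
$$L(w,z)=\log\frac{f(w)-f(z)}{w-z}=\sum_{j,k\in{\mathbb Z}}c_{j,k}w^jz^k\,.$$
Since $S_zf=6\,\partial_w\partial_zL|_{w=z}$, we have $c_0=-6\sum_n n^2c_{-n,n}$.

Let $\H=\H_+\oplus\H_-$ be the space of functions $u=\sum a_kz^k$ on the unit circle modulo constants, with $\|u\|^2=\sum|k||a_k|^2$, split according to the sign of $k$. Let $P_0$ be the orthogonal projection onto $\H_+$, and let $\nu=z\partial_z$.

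Let $P$ be the Cauchy projection of the curve $f(\{|z|=1\})$, transplanted to the circle. Its range consists of the functions $F\circ f$ with $F$ holomorphic inside the curve. Its kernel consists of those with $F$ holomorphic outside the curve, including at $\infty$. One has
$$(P-P_0)u(z)=\frac1{2\pi i}\oint u(w)\,\partial_wL(w,z)\,dw\,.$$
The kernel of this integral operator is analytic, and its $n$-th diagonal matrix element is $-nc_{-n,n}$. Therefore
\begin{equation}\label{ctr}
c_0=6\,\tr\,\nu(P-P_0)\,.
\end{equation}

Let $u=F\circ f$ be in the range of $P$. The integral of $|F'|^2$ over the interior of the curve $f(\{|z|=\sqrt\rho\})$ equals $\pi\sum_{k\in\mathbb Z}k|a_k|^2\rho^k$, so this sum is nonnegative. With $R=\rho^{|\nu|/2}$ this reads $\|R^{-1}u_-\|\leq\|Ru_+\|$. Thus the range of $P$ lies in the graph of an operator
$$A=RG_1R:\H_+\to\H_-\,,\qquad\|G_1\|\leq1\,.$$
In the same way the kernel of $P$ lies in the graph of $B=RG_2R:\H_-\to\H_+$, where $\|G_2\|\leq1$.

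Since $\|A\|,\|B\|<1$, the two graphs are complementary. Hence both inclusions are equalities, and the diagonal blocks of $P$ are $(1-BA)^{-1}$ and $-A(1-BA)^{-1}B$. Now (\ref{ctr}) becomes
$$c_0=6\sum_{n\geq1}\Big(\tr|\nu|(BA)^n+\tr|\nu|(AB)^n\Big)\,.$$
After a cyclic permutation, each operator here is a product of contractions, one factor $|\nu|R^2$, and $2n-1$ factors $R^2$. As $\rho\leq1/2$, the singular values of these last two operators on $\H_\pm$, in decreasing order, are $k\rho^k$ and $\rho^k$, $k\geq1$. By Horn's inequality for the singular values of a product (\cite{Simon}, Chapter 1), each trace is at most $\sum_kk\rho^{2nk}$ in modulus. It remains to sum over $n$. $\square$

\subsection{Asymptotics of the $W$-volume}

We call the family {\it symmetric} if $\Sigma$ is a flat cylinder (Case I) or a pair of caps (Case II).

\begin{proposition}\label{volume}
There is a constant $\kappa$, independent of $\Sigma$ and $M'$, with the following property. If the family is symmetric or $X_T$ has genus $g>1$, then
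$$W(M_T,h_T)=W(M',h')-\frac{\pi T}{2}+\kappa+r_1(T)\,,$$
where
\begin{equation}\label{r1}
|r_1(T)|\leq-6\pi\sum_{k\geq1}\log(1-\rho^{2k})\qquad\text{for }\rho\leq1/2\,.
\end{equation}
For all $T>0$ one has $|r_1(T)|\leq C(1+1/T)$ with an absolute constant $C$.
\end{proposition}

{\bf Proof.} We first show that
\begin{equation}\label{omega}
W(M_T,h_T)=W(M',h')+\omega(T)+o(1)\,,\qquad T\to\infty\,,
\end{equation}
where the function $\omega$ is independent of $\Sigma$ and $M'$. We pass from $(M',h')$ to $(M_T,h_T)$ in four steps.

1. Insert a cylinder of length $T$ between $\Sigma$ and each cap. By rotational symmetry this amounts to a conformal change of $h'$ inside the caps. By (\ref{anom}), $W$ changes by a function of $T$ alone. Each of the two disks now has a coordinate $z=z_\pm$, $|z|<1$, and the metric is $|dz/z|^2$ for $|z|\geq e^{-T}$. The surface $X_T$ is obtained by the gluing $z_+z_-=e^{-T}$.

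2. On each disk normalize the developing map of $\partial M'$ so that it is $w=z+O(z^3)$. In $|z|\leq e^{-T/4-1}$ replace the metric by the one given by the same expression with $w$ in place of $z$. Interpolate the conformal factor in the band $e^{-T/4-1}\leq|z|\leq e^{-T/4}$. The logarithm of this factor is exponentially small in $T$, together with its derivatives. By (\ref{anom}), $W$ changes by $o(1)$.

3. The round disks $|w_\pm|<e^{-T/3}$ are embedded and disjoint in $X'$. So the half-spaces over them are embedded and disjoint in $M'$. Remove the smaller half-spaces over $|w_\pm|<e^{-T/2}$, and glue the two boundary planes by the isometry extending $w_+w_-=e^{-T}$. This is Klein's combination. It produces a hyperbolic handlebody $\widetilde M_T$, and the boundary metric descends to a smooth metric $\tilde h_T$.

Outside the larger half-spaces neither the manifold nor, for large $r$, the set $N_r$ has changed. Inside them everything, both before and after the gluing, is given in the coordinates $w_\pm$ by expressions depending only on $T$ and $r$. So $W$ changes by a function of $T$ alone.

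4. Interpolating between $w$ and $z$ in the two bands gives a diffeomorphism of the compact handlebodies $\widetilde M_T\to M_T$. On the boundary it is an isometry from $\tilde h_T$ to $h_T$ outside the bands. Near the bands both metrics tend in $C^\infty$ to the metric of the flat cylinder.

Join the two metrics linearly and apply (\ref{var}). Each point of the bands is the center of an isothermal coordinate disk of fixed size, on which the developing map is univalent. By the Kraus inequality, $|Sf|\leq6/a^2$ at the center of a disk of univalence of radius $a$. So the Schwarzian in (\ref{var}) is bounded on the bands, while $\mu$ and $\dot K$ are supported there and tend to zero. Hence $W$ changes by $o(1)$. This proves (\ref{omega}).

For a symmetric family $w=z$. Steps 2 and 4 are then void, and (\ref{omega}) holds without a remainder. Taking for $\Sigma$ a cylinder and using Example 2, we get $\omega(T)=-\pi T/2+\kappa$. Thus $r_1=0$ for symmetric families, and $r_1(T)\to0$ in general.

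Now let $g>1$. Let $\xi=x+iy$, $|x|\leq T/2$, be the flat coordinate on the cylinder of $X_T$, and put $z=e^\xi$. Then $S_\xi f=z^2S_zf-1/2$. Lengthening the cylinder at unit speed corresponds to $\dot K=0$ and $\mu=\beta(x)/2$, where $\beta$ is a bump function with integral one. So (\ref{var}) gives
$$\frac{d}{dT}W(M_T,h_T)=\pi\,\Re\Big(c_0-\frac12\Big)\,,\qquad\text{that is,}\qquad r_1'(T)=\pi\,\Re\,c_0\,.$$
Integrating the bound of Lemma \ref{univ} from $T$ to $\infty$ yields (\ref{r1}). For $T<\log2$ the Kraus inequality, applied in disks of radius $T/2$ centered on the circle $x=0$, gives $|c_0|\leq1/2+24/T^2$. This proves the last assertion. $\square$

\section{Surgery and estimates}

\subsection{Analytic surgery along a cylinder}

We use the following form of Theorem B* of \cite{BFK} (see also \cite{Lee}). Let $\Gamma$ be a union of disjoint circles on a closed connected surface, and let the metric be a product near $\Gamma$. Then
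\begin{equation}\label{BFK}
\frac{\dets\Delta}{\Area}=C_\Gamma\,\det\Delta_D\;\dets{\cal R}\,.
\end{equation}
Here $\Delta_D$ is the Dirichlet Laplacian on the complement of $\Gamma$, and ${\cal R}$ is the sum of the Dirichlet-to-Neumann operators of the two sides. The constant $C_\Gamma$ depends only on the lengths of the circles.

Write $d(X)=\log(\dets\Delta/\Area)$, summed over the components of $X$.

\begin{proposition}\label{deter}
There is a constant $\kappa_\epsilon$, depending only on the case, such that
$$d(X_T)=d(X')-\frac T6+\epsilon\log T+\kappa_\epsilon+r_2(T)\,,$$
where $r_2(T)\to0$ as $T\to\infty$, and
\begin{equation}\label{r2}
r_2(T)\geq4\sum_{k\geq1}\log(1-\rho^k)\qquad\text{for all }T>0\,.
\end{equation}
\end{proposition}

{\bf Proof.} Apply (\ref{BFK}) along $\Gamma=\partial\Sigma$ to $X_T$ and to the components of $X'$. The Dirichlet determinant of $\Sigma$ cancels, and that of a cap is a constant. The Dirichlet determinant of the cylinder is (\cite{Weis})
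\begin{equation}\label{cyl}
\frac T\pi\,e^{-T/6}\prod_{k\geq1}(1-\rho^{2k})^2\,.
\end{equation}

It remains to compare $\dets(\N+\N_T)$ with $\dets(\N+|\nu|)$. Here $\N\geq0$, $\N_T$ and $|\nu|$ are the Dirichlet-to-Neumann operators of $\Sigma$, of the cylinder and of the pair of caps. The operator $|\nu|$ multiplies the $k$-th Fourier mode on either circle by $|k|$.

Let $e$ be the function equal to $1$ on one circle and $-1$ on the other. Separation of variables gives $\N_T1=0$ and $\N_Te=(2/T)e$. On the two modes with number $k\neq0$ the operator $\N_T$ has eigenvalues $|k|\tanh(|k|T/2)$ and $|k|\coth(|k|T/2)$. In particular, $\N_T-|\nu|$ is smoothing, and its trace norm tends to zero as $T\to\infty$.

Let $S$ be the restriction of $\N+|\nu|$ to the orthogonal complement $E$ of its kernel. In Case I, $E=\{1\}^\perp$. In Case II, $E=\{1,e\}^\perp$, and $e$ is an eigenvector of $\N+\N_T$ with eigenvalue $2/T$. In both cases $E$ is invariant under $\N$, $\N_T$ and $|\nu|$. A smoothing perturbation multiplies a zeta-regularized determinant by the corresponding Fredholm determinant, so
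\begin{equation}\label{ratio}
\frac{\dets(\N+\N_T)}{\dets(\N+|\nu|)}=\Big(\frac2T\Big)^{1-\epsilon}J(T)\,,\qquad
J(T)={\det}_E\big(1+S^{-1/2}(\N_T-|\nu|)S^{-1/2}\big)\,.
\end{equation}
Clearly $J(T)\to1$ as $T\to\infty$.

The list of eigenvalues shows that $\N_T-|\nu|\geq-|\nu|^{1/2}Q|\nu|^{1/2}$. Here $Q\geq0$ has the nonzero eigenvalues $1-\tanh(kT/2)$, $k\geq1$, each of multiplicity two. Since $\N\geq0$, the operator $U=|\nu|^{1/2}S^{-1/2}$ is a contraction. By the min-max principle,
$$J(T)\geq\det(1-U^*QU)\geq\det(1-Q)=\prod_{k\geq1}\Big(\frac{1-\rho^k}{1+\rho^k}\Big)^2\,.$$
By (\ref{cyl}) and (\ref{ratio}) the proposition holds with $r_2=\log J+2\sum_k\log(1-\rho^{2k})$. $\square$

\subsection{Symmetric case and the surgery inequality}

Introduce the increasing function
\begin{equation}\label{lambda}
\lambda(m)=\log(2m)+4\sum_{k\geq1}\log(1-e^{-2\pi km})+2\sum_{k\geq1}\log(1-e^{-4\pi km})\,.
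\end{equation}

Let $X$ be a Riemann surface containing an open annulus of modulus $m$, which we view as a flat cylinder. Cut $X$ along the middle circle, prolong the two halves of the cylinder to infinity, and fill in the two punctures. Call the resulting surface $X'$. Any filling $M'$ of $X'$ by handlebodies gives a Schottky filling $M$ of $X$ by attaching a 1-handle.

\begin{theorem}\label{surgery}
Let $X$ have genus $g>1$ and let $m\geq1/8$. Then
\begin{equation}\label{step}
\D(M)\leq\D(M')-\begin{cases}\lambda(m)&\text{if the annulus is nonseparating,}\\ \lambda(m)-\log(2m)&\text{if it is separating.}\end{cases}
\end{equation}
For every $m>0$ one has $\D(M)\leq\D(M')+C(1+1/m)$ with an absolute constant $C$.
\end{theorem}

{\bf Proof.} Passing to a slightly shorter concentric annulus changes neither $X'$ nor $M$. By continuity in $m$ we may thus assume that the flat metric extends beyond the annulus. Extend it to a smooth conformal metric on $X$. Then $X=X_T$ and $M=M_T$ for a family as in Section 2, with $T=2\pi m$. The condition $m\geq1/8$ implies $\rho<1/2$.

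Substitute Propositions \ref{volume} and \ref{deter} into (\ref{defD}). The terms linear in $T$ cancel, and we get
\begin{equation}\label{exact}
\D(M_T)=\D(M')-\epsilon\log(2m)+\tilde\kappa_\epsilon+\frac{r_1(T)}{3\pi}-r_2(T)\,,
\end{equation}
where $\tilde\kappa_\epsilon$ depends only on the case.

We evaluate $\tilde\kappa_\epsilon$ on the symmetric families, letting $T\to\infty$. In Case II all the handlebodies are balls, so $\tilde\kappa_0=0$ by Example 1. In Case I, with $\Sigma$ a cylinder of length $b$, the manifold $M'$ is a ball and $M_T$ is a solid torus with $\Im\tau=m+b/2\pi$. By (\ref{torus}), $\D(M_T)=-\log(2m)+o(1)$, so $\tilde\kappa_1=0$.

Now (\ref{step}) follows from (\ref{exact}), (\ref{r1}) and (\ref{r2}). The last assertion follows from the last assertion of Proposition \ref{volume} and the inequality $-\sum_k\log(1-\rho^k)\leq\pi^2/(6T)$. $\square$

\subsection{Two estimates for hyperbolic surfaces}

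Both lemmas of this subsection follow familiar lines (cf.\ \cite{Buser} for collars and \cite{Naud} for the heat trace argument). We give the proofs because the constants matter.

For $\ell>0$ and $g\geq1$ set
$$\mathfrak m(\ell)=\frac2\ell\arccos\frac{\cosh(\ell/4)}{\cosh(\ell/2)}\,,\qquad \cosh\frac{\ell_g}{2}=\frac{1}{2\sin\frac{\pi}{12g-6}}\,,\qquad m_g=\mathfrak m(\ell_g)\,.$$
For $g=1$ this means $m_1=\mathfrak m(0+)=\sqrt3/2$.

\begin{lemma}\label{collar}
The sequence $m_g$ is decreasing. Every Riemann surface of genus $g>1$ contains a homotopically nontrivial annulus of modulus $m_g$.
\end{lemma}

{\bf Proof.} The function $\theta(x)=\arccos(\cosh x/\cosh2x)$ vanishes at $0$. With $c=\cosh x$ one has
$$\theta'(x)=\frac{2c^2+1}{(2c^2-1)\sqrt{4c^2-1}}\,,$$
which is decreasing for $x>0$. Hence $\mathfrak m(\ell)=2\theta(\ell/4)/\ell$ is decreasing, and so is $m_g$.

Let $\gamma$ be a shortest closed geodesic of the surface, of length $\ell$. It is simple. By a theorem of Bavard \cite{Bav}, an embedded open disk in a closed hyperbolic surface of genus $g$ has radius at most $\ell_g/2$. So $\ell\leq\ell_g$.

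Let $w$ be the half-width of the largest embedded open collar of $\gamma$. There is a geodesic arc of length $2w$ which is orthogonal to $\gamma$ at both ends. Close it up by an arc of $\gamma$ of length $a\leq\ell/2$. The resulting loop is homotopically nontrivial, since there are no geodesic bigons in the hyperbolic plane.

The half-trace of its holonomy has modulus $\cosh w\cosh(a/2)$ if the first arc joins the opposite sides of $\gamma$, and $\sinh w\sinh(a/2)$ otherwise. This modulus is at least $\cosh(\ell/2)$. In both cases $\cosh w\geq\cosh(\ell/2)/\cosh(\ell/4)$. The collar therefore has modulus
$$\frac2\ell\arccos\frac1{\cosh w}\geq\mathfrak m(\ell)\geq m_g\,.\qquad\square$$

\begin{lemma}\label{selberg}
Let $\gamma_E$ be Euler's constant. For every surface $X$ of genus $g>1$ and every $t_0>0$,
$$\log Z_X'(1)\leq\gamma_E+\log t_0+(g-1)I(t_0)\,,\qquad I(t_0)=\int_{t_0}^\infty e^{-t/4}\frac{dt}{t^2}\,.$$
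In particular, $Z_X'(1)<2\pi(g-1)$.
\end{lemma}

{\bf Proof.} The identity term in Selberg's formula for $\tr e^{-t\Delta}$ is
$$2(g-1)\int_0^\infty e^{-(1/4+r^2)t}\,r\tanh(\pi r)\,dr\leq\frac{g-1}{t}\,e^{-t/4}\,.$$
Let $\Theta(t)$ be the remaining sum over closed geodesics. It is positive. Since $\tr e^{-t\Delta}\geq1$, we also have $\Theta(t)\geq1-(g-1)e^{-t/4}/t$.

For $s>1$, termwise integration gives
$$\log Z_X(s)=-\int_0^\infty\Theta(t)\,e^{-s(s-1)t}\,\frac{dt}t\,.$$
Use the first bound on $\Theta$ for $t<t_0$ and the second for $t>t_0$. As $s\to1$ we get
$$\log Z_X(s)\leq\gamma_E+\log\big(s(s-1)t_0\big)+(g-1)I(t_0)+o(1)\,,$$
which is the first claim. For the second, take $t_0=g-1$ and use $I(t_0)<1/t_0$ and $\gamma_E+1<\log2\pi$. $\square$

\subsection{General case}

Set $\Lambda_g=\lambda(m_1)+\dots+\lambda(m_g)$. Let $b_g$ be the supremum of $\log\frac{Z_X'(1)}{2\pi(g-1)}$ over the surfaces of genus $g$. We need the following numerical bounds.
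$$
\begin{array}{r|rrrrrrrr}
g&1&2&3&4&5&6&7&8\\ \hline
m_g>&0.866&0.620&0.537&0.491&0.462&0.440&0.423&0.410\\
\lambda(m_g)>&0.53&0.12&-0.08&-0.23&-0.33&-0.42&-0.50&-0.56\\
\Lambda_g>&0.53&0.65&0.57&0.34&0.01&-0.41&-0.91&-1.47\\
b_g<&&-0.74&-0.71&-1.04&-1.25&-1.40&-1.51&-1.60\\
b_g-\Lambda_g<&&-1.39&-1.28&-1.38&-1.26&-0.99&-0.60&-0.13
\end{array}
$$
The first row comes from the definition of $m_g$. The second follows from the first and from the inequality
\begin{equation}\label{easy}
\lambda(m)\geq\log(2m)-4\rho-9\rho^2\,,\qquad\rho=e^{-2\pi m}\leq0.1\,.
\end{equation}
To see (\ref{easy}), expand (\ref{lambda}) as $\log(2m)-4\rho-8\rho^2-\frac{16}3\rho^3-10\rho^4-\dots$; the coefficient of $\rho^n$ is at most $6n$ in modulus. The fourth row is Lemma \ref{selberg} with $t_0=1$ for $g=2$ and $t_0=3$ for $g\geq3$. Here $I(1)<0.518$ and $I(3)<0.0724$.

\begin{proposition}\label{induction}
Every Riemann surface $X$ of genus $1\leq g\leq8$ bounds a hyperbolic handlebody $M$ with $\D(M)\leq-\Lambda_g$.
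\end{proposition}

{\bf Proof.} For $g=1$ choose the period $\tau$ with $\Im\tau\geq\sqrt3/2$ and use (\ref{torus}).

For $g>1$ take the annulus of modulus $m_g$ given by Lemma \ref{collar}. Fill the components of $X'$ by the induction hypothesis and apply Theorem \ref{surgery}. If the annulus is nonseparating, then
$$\D(M)\leq-\Lambda_{g-1}-\lambda(m_g)=-\Lambda_g\,.$$

If it is separating, the components of $X'$ have genera $g^+,g^-\geq1$ with $g^++g^-=g$. The sequence $\lambda(m_j)$ is decreasing, so $\Lambda_{g^+}+\Lambda_{g^-}\geq\Lambda_1+\Lambda_{g-1}$. Therefore
$$\D(M)\leq-\Lambda_g-\Lambda_1+\log(2m_g)\,.$$
Since $m_g\leq m_2<0.63$, we have $\log(2m_g)<0.24<\Lambda_1$. $\square$

Combining Proposition \ref{induction} with (\ref{VRD}) and the last row of the table, we obtain the main result.

\begin{theorem}\label{main}
Every compact Riemann surface $X$ of genus $2\leq g\leq8$ has a Schottky filling $M$ with
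$$V_R(M)\leq3\pi\Big(\log\frac{Z_X'(1)}{2\pi(g-1)}-\Lambda_g\Big)\,.$$
The right-hand side is less than the corresponding number in (\ref{values}). In particular, Maldacena's conjecture holds for $g\leq8$.
\end{theorem}

The same argument gives the following in higher genus.

\begin{corollary}\label{allg}
Let $X$ have genus $g>8$.

(i) $X$ has a Schottky filling with $V_R\leq Cg\log g$, where $C$ is an absolute constant.

(ii) Suppose that $X$ has $g-5$ disjoint simple closed geodesics of length at most $2.2$ whose complement is connected. Then $X$ has a Schottky filling with $V_R<0$.
\end{corollary}

{\bf Proof.} By (\ref{VRD}) and Lemma \ref{selberg}, $V_R(M)<3\pi\D(M)$ for every Schottky filling.

For (i), repeat the induction of Proposition \ref{induction} using the last assertion of Theorem \ref{surgery}. Since $1/m_g=O(\log g)$, the step in genus $g$ adds $O(\log g)$. The induction closes because
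$$g^+\log g^++g^-\log g^-\leq(g-1)\log(g-1)\leq g\log g-\log g\,.$$

For (ii), the standard collars of the given geodesics are disjoint (\cite{Buser}, Theorem 4.1.1). The collar of a geodesic of length $\ell\leq2.2$ has modulus $\frac2\ell\arcsin\frac1{\cosh(\ell/2)}>0.58$, and $\lambda(0.58)>0$ by (\ref{easy}). Apply Theorem \ref{surgery} to these collars one after another, and then apply Proposition \ref{induction} in genus five. This gives $\D(M)\leq-\Lambda_5<0$. $\square$

Finally, we use a theorem of Bridgeman, Brock and Bromberg (\cite{BBB}, Corollary 1.3): a convex co-compact hyperbolic 3-manifold with nonempty incompressible boundary has $V_R\geq0$. By Theorem \ref{main}, such a manifold is never a filling of least volume when $g\leq8$. In genus two this accounts for all the competitors of the handlebodies.

\begin{theorem}\label{dom}
Every compact Riemann surface $X$ of genus two has a Schottky filling $M$ such that
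$$V_R(M)<V_R(N)-13$$
for all fillings $N$ of $X$ which are not handlebodies.
\end{theorem}

{\bf Proof.} Suppose that a filling $N$ of $X$ has compressible boundary, and cut it along a compressing disk. Each resulting piece is irreducible and is bounded by a torus. Its fundamental group is a subgroup of a convex co-compact group, so it contains no ${\mathbb Z}^2$. Hence the torus is compressible and the piece is a solid torus. It follows that $N$ is a handlebody.

Thus every filling which is not a handlebody has incompressible boundary, and so $V_R(N)\geq0$. Theorem \ref{main} provides a Schottky filling with $V_R(M)<-13$. $\square$

\end{document}
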